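\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{que}{Question}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\diag}{diag}

\title[Lyapunov spectrum and thermodynamic limit]{Lyapunov spectrum, thermodynamic limit and crossover for products of locally coupled random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lyapunov exponents of a spatially extended system are expected to have a limiting distribution as the volume grows, a problem that goes back to Ruelle. We prove this in every dimension for lattice systems with finite-range coupling and continuously distributed on-site randomness. Examples are the Anderson model on a strip of growing width and a class of noisy nonlinear coupled map lattices. The number of factors $M$ and the linear size $N$ may tend to infinity together. On a torus the limit does not depend on their ratio. In a box there are three regimes, $M/N\to\infty$, $M/N\to\gamma\in(0,\infty)$ and $M/N\to0$, and the limits in time and in volume need not commute. All the limits are determined by one convex function. We also find the limiting eigenvalue distribution of the Hatano--Nelson model in every dimension.
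\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Lyapunov spectra of extended systems}

In 1982 Ruelle \cite{Ru} suggested that the characteristic exponents of a turbulent fluid, counted per unit volume, have a limiting distribution in a large container. Livi, Politi and Ruffo \cite{LPR} observed such a limit numerically in chains of oscillators. Under the name of extensivity, it has since become a basic assumption in the study of space-time chaos; see \cite{PP}.

We study the problem for the following recursion. Let $\Lambda=\{1,\dots,N\}^d$, $V=N^d$, and
\begin{equation}\label{rec}
\psi_{t+1}=(A+W_t)\psi_t+b\psi_{t-1},\qquad (A\psi)(x)=\sum_{y\ne0}c_y\psi(x+y).
\end{equation}
Here $W_t=\diag(w(t,x))_{x\in\Lambda}$ is random, while $b$ and the $c_y$ are fixed complex numbers. Only finitely many $c_y$ are nonzero, and $c_y\neq0$ for $|y|=1$. Outside $\Lambda$ the function $\psi$ is continued periodically (the \emph{torus}) or by zero (the \emph{box}). The evolution is given by
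\begin{equation}
\Pi_M=X_M\cdots X_1,\qquad X_t=\begin{pmatrix}A+W_t&bI\\ I&0\end{pmatrix}.
\end{equation}
For $b=-1$ this includes the transfer matrices of the Anderson model on $\Z\times\Lambda$. For $b=0$ it is the linearization of a coupled map lattice. The singular values $\sigma_1\ge\dots\ge\sigma_{2V}$ of $\Pi_M$ define the finite-time exponents and the Lyapunov exponents
\[
\lambda_{k,M}=M^{-1}\log\sigma_k,\qquad \lambda_k=\lim_{M\to\infty}\lambda_{k,M}.
\]
The question is whether the empirical distribution of the $\lambda_k$ converges as $N\to\infty$.

For full matrices with i.i.d.\ entries the answer is the triangle law of Newman \cite{Ne} and Isopi and Newman \cite{IN}. Eckmann and Wayne \cite{EW1,EW2} investigated random matrix models of extended systems and related the top exponent of positive matrices to directed polymers; see \cite{MSK} for recent numerical work on the whole spectrum in that setting. For Anderson strips, the Thouless formula \cite{CS} gives the sum of the positive exponents, but not their distribution. Sinai \cite{Si} proposed to send the volume to infinity before the time, and an infinite-volume spectrum exists very generally by a theorem of Bowen, Hayes and Lin \cite{BHL}. That leaves the original order of limits open, because sums of top exponents are in general only upper semicontinuous. We know of no earlier proof of convergence for the Anderson strip or for \eqref{rec} in general.

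\subsection{Joint limits}

For products of $M$ complex Ginibre matrices of size $N$, Liu, Wang and Wang \cite{LWW} connected the two orders of limits by letting $M$ and $N$ grow together. They start from a contour integral that is exact for finite $M$ and $N$, and move its contours to a saddle point. This yields three kinds of local statistics, according to whether $M/N$ tends to infinity, to a positive constant or to zero. The intermediate regime was found independently by Akemann, Burda and Kieburg \cite{ABK}, and it also appears for isotropic disordered wires \cite{WW}. The global spectrum of full i.i.d.\ matrices does not depend on the ratio \cite{HJ}.

Following \cite{LWW}, we let $M$ and $N$ grow together and distinguish three regimes of $M/N$, although no correlation kernel is available for \eqref{rec}. Our exact expression is a family of minors of a space-time matrix. We use the freedom to conjugate this matrix by $e^{u(t,x)}$. The saddle point is then a function $u$ on a space-time box, and $M/N$ enters as the aspect ratio of the box. Unlike in the mean-field case, the ratio is already visible in the global spectrum.

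\subsection{Main results}

The field $w$ on $\Z\times\Lambda$ may be complex and may depend on $N$. We write $z=(t,x)$ and assume that $|w|\le L$ and that the following hold, with constants independent of $N$.

\begin{itemize}
\item[(H1)] There are $s\in(0,1)$ and $C_0<\infty$ such that, for each $z$, the conditional law $\nu$ of $w(z)$ given all other values of $w$ satisfies $\sup_{\zeta\in\mathbb C}\int|a-\zeta|^{-s}\nu(da)\le C_0$ almost surely.
\item[(H2)] There are an i.i.d.\ field $(\omega_z)_{z\in\Z^{d+1}}$ and a measurable function $\varphi$ with $|\varphi|\le L$ such that $w_\infty(z)=\varphi(\omega_{z+\cdot})$ satisfies
\[
\lim_{N\to\infty}\sup_t\frac1V\sum_{x\in\Lambda}\E|w(t,x)-w_\infty(t,x)|=0 .
\]
\end{itemize}
Both hold for bounded real i.i.d.\ variables with a H\"older continuous distribution function.

For $(g,h)\in\R\times\R^d$ define an operator on $\ell^2(\Z^{d+1})$ by
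\[
(\mathsf D_{g,h}\psi)(t,x)=w_\infty(t,x)\psi(t,x)+\sum_yc_ye^{h\cdot y}\psi(t,x+y)+be^{-g}\psi(t-1,x)-e^{g}\psi(t+1,x),
\]
and put
\begin{equation}\label{F}
F_\ep(g,h)=\tfrac12\E\big\langle\delta_0,\log(\ep^2+\mathsf D_{g,h}^*\mathsf D_{g,h})\delta_0\big\rangle,\qquad F=\lim_{\ep\downarrow0}F_\ep .
\end{equation}
Thus $e^F$ is a Fuglede--Kadison determinant. We will see that $F$ is finite, convex and Lipschitz. We describe the finite-time spectrum by
\begin{equation}
S_{M,N}(g)=\frac1V\sum_{k=1}^{2V}(\lambda_{k,M}-g)_+,\qquad
\mu_{M,N}=S_{M,N}''=\frac1V\sum_{k:\ \lambda_{k,M}>-\infty}\delta_{\lambda_{k,M}} .
\end{equation}

\begin{thm}[Commuting limits on the torus]\label{torus}
On the torus, as $M,N\to\infty$ in any manner,
\[
S_{M,N}(g)\to F(g,0)-g\quad\text{in $L^1$, for every $g\in\R$.}
\]
Moreover, $\mu_{M,N}$ converges weakly in probability to the measure $\partial_g^2F(\cdot,0)$.
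\end{thm}

In the box we distinguish three cases:
\begin{enumerate}
\item[I)] the long-time regime, $M/N\to\gamma=\infty$;
\item[II)] the proportional regime, $M/N\to\gamma\in(0,\infty)$;
\item[III)] the large-volume regime, $M/N\to\gamma=0$.
\end{enumerate}
The corresponding functions are
\begin{equation}\label{var}
\begin{gathered}
\cF_\infty(g)=\inf_{h\in\R^d}F(g,h),\qquad \cF_0(g)=F(g,0),\\
\cF_\gamma(g)=\inf_U\int_{[0,1]^{d+1}}F(g+\partial_tU,\gamma\nabla_xU)\,dt\,dx\qquad(0<\gamma<\infty),
\end{gathered}
\end{equation}
where $U$ ranges over the $C^1$ functions on $[0,1]^{d+1}$ that vanish at $t=0$ and $t=1$.

\begin{thm}[Crossover in the box]\label{box}
In the box, let $M,N\to\infty$ with $M/N\to\gamma\in[0,\infty]$. Then
\[
S_{M,N}(g)\to\cF_\gamma(g)-g\quad\text{in $L^1$, for every $g\in\R$,}
\]
and $\mu_{M,N}$ converges weakly in probability to $\cF_\gamma''$.
\end{thm}

These results also apply to nonlinear dynamics. Let $b=0$, let the $c_y$ be real, and consider the coupled map lattice on $[0,1)^\Lambda$,
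\begin{equation}\label{cml}
\xi_{t+1}(x)=f(\xi_t(x))+(A\xi_t)(x)+\eta_{t+1}(x)\pmod 1 .
\end{equation}
Here $f$ is real analytic on $[0,1]$ and not affine. The noise variables are i.i.d., with a Lipschitz density $\rho\ge\rho_0>0$ on $\R/\Z$. The linearization of \eqref{cml} is \eqref{rec} with $w(t,x)=f'(\xi_t(x))$.

\begin{thm}[Extensivity]\label{ext}
Suppose, in addition to \textup{(H1)} and \textup{(H2)}, that $w$ is stationary in $t$. As $N\to\infty$, the quantity $V^{-1}\sum_k(\lambda_k-g)_+$ converges in $L^1$ to $F(g,0)-g$ on the torus, and to $\cF_\infty(g)-g$ in the box. The empirical distribution of the finite Lyapunov exponents converges accordingly. The hypotheses hold for
\begin{enumerate}
\item the Anderson model on $\Z\times\Lambda$ at any energy, with a bounded i.i.d.\ potential whose distribution function is H\"older continuous;
\item the stationary solution of \eqref{cml}, provided that $\|\rho'\|_{L^1}\sum_y|c_y|<\rho_0/2$.
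\end{enumerate}
\end{thm}

\begin{rem}
At $g=0$, Theorem \ref{ext} says that the sum of the positive exponents per site converges. The condition in (2) does not restrict the size of $f'$, so strongly chaotic lattices are included. Randomness is essential to our proof, and Ruelle's problem for deterministic equations is not addressed.
\end{rem}

\begin{rem}
Several ingredients are borrowed. The relation between transfer matrices and determinants with an imaginary gauge field is classical; see \cite{HN,Mo}. Formula \eqref{var} resembles the variational principle for dimers \cite{CKP,KOS}, with $F$ as the Ronkin function, though our weights need not be positive. Claim \ref{stable} below adapts the capacity argument of Gurvits \cite{Gu}, in the form given by Anari and Oveis Gharan \cite{AO}. We combine it with fractional moments, as in \cite{AM}, to show that diagonal noise controls small singular values up to a diagonal similarity. Convexity and translation invariance then determine the similarity.
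\end{rem}

Section \ref{proofs} contains the proofs. Section \ref{disc} compares the three regimes, gives two more applications and lists some questions.

\section{Proofs of main theorems}\label{proofs}

We fix $g$ and take $N$ large compared with the range of $A$. Constants $C$ do not depend on $M$ or $N$. We write $\cF$ for $F(g,0)$ on the torus and for $\cF_\gamma(g)$ in the box, and $gt$ for the function $(t,x)\mapsto gt$.

We need a translation invariant version $\hat w$ of the field. Let
\[
w_r(z)=\E\big[w_\infty(z)\mid\omega_{z'},\ |z'-z|_\infty\le r\big],
\]
so that $\E|w_r(0)-w_\infty(0)|\to0$ as $r\to\infty$. In the box, let $\hat w=w_\infty$. On the torus, let $\hat w$ be the field $w_r$ with $r=\lfloor\sqrt N\rfloor$, computed from the spatially periodic continuation of $\omega|_{\Z\times\Lambda}$. In both cases $\hat w$ is translation invariant in law and satisfies the limit in (H2).

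\subsection{Regularized determinants}

For a square matrix $Y$, let $Y[I,J]$ be the minor obtained by \emph{deleting} the rows $I$ and the columns $J$, where $|I|=|J|$. For a real function $u$ on the index set, put $Y_u=e^{-u}Ye^u$ and $u(I)=\sum_{z\in I}u(z)$. By the Cauchy--Binet formula,
\begin{equation}\label{CB}
\det(\ep^2+Y_u^*Y_u)=\sum_{|I|=|J|}\ep^{2|I|}\,|Y[I,J]|^2e^{2u(I)-2u(J)} .
\end{equation}
For a finite set $Q\subset\Z\times\Lambda$, let $D$ be the principal submatrix on $Q$ of the operator
\[
(D\psi)_t=(A+W_t)\psi_t+b\psi_{t-1}-\psi_{t+1},
\]
and define
\[
\Psi^Q_\ep(u;w)=\tfrac12\log\det(\ep^2+D_u^*D_u),\qquad 0<\ep\le1 .
\]
The first three of the following properties are read off from \eqref{CB}.

\begin{itemize}
\item[(P1)] $\Psi^Q_\ep$ is convex in $u$, is unchanged when a constant is added to $u$, and is at least $\log|\det D|$.
\item[(P2)] If $\|v\|_\infty\le K$, then $\Psi^Q_\ep(u+v)\ge\Psi^Q_{\ep e^{-2K}}(u)$.
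\item[(P3)] If $Q'\subset Q$, then $\Psi_\ep^Q(u)\ge\Psi_\ep^{Q'}(u)+|Q\setminus Q'|\log\ep$.
\item[(P4)] Replacing $Y$ by $Y'$ changes $\frac12\log\det(\ep^2+Y^*Y)$ by at most $(2\ep)^{-1}\sum_{z,z'}|Y_{zz'}-Y'_{zz'}|$. In particular, uniformly in $u$,
\[
|\Psi^Q_\ep(u;w)-\Psi^Q_\ep(u;w')|\le(2\ep)^{-1}\|w-w'\|_{\ell^1(Q)} .
\]
\item[(P5)] Let the sets $Q$ be boxes that converge to a box $\Omega$ in the coordinates $(t/M,x/N)$. Suppose that the nearest-neighbour increments of $u$ converge uniformly to a continuous field $\mathbf p:\Omega\to\R^{d+1}$. Then, for the field $w$ or $\hat w$,
\[
(MV)^{-1}\E\Psi^Q_\ep(u)\to\int_\Omega F_\ep(\mathbf p).
\]
\end{itemize}

For (P4), the differential is $\operatorname{Re}\operatorname{tr}[(\ep^2+Y^*Y)^{-1}Y^*dY]$, and $\|(\ep^2+Y^*Y)^{-1}Y^*\|\le(2\ep)^{-1}$.

For (P5), first replace the field by $w_\infty$, using (P4). The matrices $D_u$ are uniformly bounded, so $\log(\ep^2+\cdot)$ may be approximated uniformly by a polynomial. A diagonal entry of a polynomial in $D_u^*D_u$ involves only entries within a bounded distance. Away from the boundary, its mean therefore differs by $o(1)$ from the corresponding mean for $\mathsf D_{\mathbf p(t/M,x/N)}$. This proves (P5).

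Next, let $P$ be a nonzero polynomial in finitely many $w(z)$, affine in each of them. For a set $T$ of sites write $\partial_T=\prod_{z\in T}\partial/\partial w(z)$. Then
\begin{equation}\label{frac}
\E|\partial_TP/P|^s\le C_0^{|T|}.
\end{equation}
Indeed, by (H1) and induction such a polynomial is almost surely nonzero. We may assume $\partial_TP\not\equiv0$. For $z\in T$ we have $P=(w(z)-\zeta)\,\partial_zP$, where $\zeta$, $\partial_zP$ and $\partial_TP$ do not involve $w(z)$. So (H1) gives $\E|\partial_TP/P|^s\le C_0\E|\partial_TP/\partial_zP|^s$, and we iterate.

With $P=\det D$ and $T=Q$, \eqref{frac} gives $\E\log|\det D|\ge-C|Q|$. Now apply (P1) and (P5) to linear functions $u$, with zero boundary conditions. They show that $F_\ep$ is convex and at least $-C$. Together with the bound on $\|\mathsf D_{g,h}\|$, this shows that $F$ is convex and
\begin{equation}\label{Fb}
-C\le F(g,h)\le C(1+|g|+|h|)\quad\text{on }\R^{d+1}.
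\end{equation}
Hence $F$ is globally Lipschitz.

\subsection{Proofs of Theorems \ref{torus} and \ref{box}}

From now on $Q=\{0,\dots,M+1\}\times\Lambda$, $n=|Q|$ and $\Psi_\ep=\Psi_\ep^Q$. Let $B$ consist of the time slices $0,M+1$, and $B'$ of the slices $0,1,M,M+1$. Put
\[
\cV=\{v:Q\to\R\mid v=0\text{ on }B\},\qquad \cV(C')=\{v\in\cV\mid\|\nabla v\|_1\le C'n\},
\]
where $\|\nabla v\|_1$ is the sum of $|v(z)-v(z')|$ over nearest-neighbour pairs. Finally, let
\[
Z=\max_{I,J\subset B}|D_{gt}[I,J]| .
\]
We use four lemmas, whose proofs are given in Section \ref{lemmas}.

\begin{lem}\label{exact}
We have $\log Z\le MV(g+S_{M,N}(g))+CV$. If $v\in\cV$ and $|v|\le K$ on $B'$, then
\[
MV(g+S_{M,N}(g))\le\Psi_\ep(gt+v;w)+C_{\ep,K}V .
\]
\end{lem}

\begin{lem}\label{saddle}
For every $\eta>0$ there is $\ep\in(0,1)$ such that, with probability tending to one,
\[
\inf_{v\in\cV}\Psi_\ep(gt+v;w)\le\log Z+\eta n .
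\]
\end{lem}

\begin{lem}\label{derand}
For $\ep,\eta\in(0,1)$ there are $\ep'\in(0,1)$ and $C'<\infty$ such that, for large $M$ and $N$, with probability at least $1-2\eta$,
\[
\inf_{v\in\cV}\Psi_\ep(gt+v;w)\ge\inf_{v\in\cV(C')}\E\Psi_{\ep'}(gt+v;\hat w)-3\eta n .
\]
\end{lem}

\begin{lem}\label{average}
In the setting of either theorem, for all $\ep'\in(0,1)$ and $C'<\infty$,
\[
\liminf\frac1n\inf_{v\in\cV(C')}\E\Psi_{\ep'}(gt+v;\hat w)\ge\cF .
\]
\end{lem}

\begin{proof}[Proof of Theorems \ref{torus} and \ref{box}]
For the upper bound, insert a test function in the second part of Lemma \ref{exact}, apply (P5), and let $\ep\downarrow0$ by monotone convergence. The test functions are as follows.
\begin{itemize}
\item On the torus and in case III, take $v=0$.
\item In case II, take $v=MU(t/(M+1),x/N)$. The increments of $gt+v$ converge to $(g+\partial_tU,\gamma\nabla_xU)$.
\item In case I, take $v=\chi(t/(M+1))\,h\cdot x$, with $\chi\in C_c^\infty(0,1)$ and $0\le\chi\le1$. Since $N/M\to0$, the increments converge to $(g,\chi h)$. Then let $\chi\uparrow1$.
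\end{itemize}
In each case we obtain $\limsup\E S_{M,N}(g)\le\cF-g$.

For the lower bound, combine the first part of Lemma \ref{exact} with Lemmas \ref{saddle}--\ref{average}. For every $\eta\in(0,1)$ and large $M,N$, they give $S_{M,N}(g)\ge\cF-g-5\eta$ with probability at least $1-3\eta$. Since $S_{M,N}(g)$ is bounded, the two bounds imply convergence in $L^1$.

For $\phi\in C_c^2(\R)$ we have $\int\phi\,d\mu_{M,N}=\int\phi''S_{M,N}$, so the measures converge vaguely. If $b\neq0$, they are supported in a fixed compact interval. If $b=0$, they have mass at most one. The limit of $S_{M,N}(g)$ vanishes for large $g$ and is at least $-g-C$ by \eqref{Fb}, so its second derivative has mass at least one. In both cases no mass is lost, and the convergence is weak.
\end{proof}

\subsection{Proofs of the lemmas}\label{lemmas}

\begin{proof}[Proof of Lemma \ref{exact}]
Write the rows $1\le t\le M$ of $D$ as $(R_1\ R_2)$, where $R_1$ contains the columns in the slices $0,1$. The square matrix $R_2$ is block triangular with diagonal blocks $-I$. The matrix $-R_2^{-1}R_1$ maps $(\psi_0,\psi_1)$ to the solution $(\psi_2,\dots,\psi_{M+1})$ of \eqref{rec}.

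Multiply $(R_1\ R_2)$ by $R_2^{-1}$. We see that the numbers $D[B,J]$, with $J\subset B'$ and $|J|=2V$, are up to sign exactly the minors of $\Pi_M$, including the empty minor $1$. The order $k$ of the minor is the number of points of $J$ in the slices $M,M+1$. Passing from $D$ to $D_{gt}$ multiplies it by $e^{gMV-gMk+O(V)}$. The largest minor of order $k$ has modulus between $4^{-V}\sigma_1\cdots\sigma_k$ and $\sigma_1\cdots\sigma_k$. Therefore
\begin{equation}\label{minors}
\log\max_{J\subset B'}|D_{gt}[B,J]|=MV(g+S_{M,N}(g))+O(V).
\end{equation}
Keeping one term in \eqref{CB} now gives the second assertion.

For the first, expand $D_{gt}[I,J]$, with $I,J\subset B$, along the rows in $B\setminus I$. These rows have bounded norm and are supported in $B'$. There are at most $2^{4V}$ terms. By Hadamard's inequality, each is at most $C^V$ times the maximum in \eqref{minors}.
\end{proof}

Lemma \ref{saddle} rests on a deterministic inequality. It compares a coefficient of a polynomial, which is a multiple contour integral, with a value at a positive saddle point.

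\begin{claim}\label{stable}
For every $n\times n$ matrix $Y$, every subset $B$ of its indices and every $\ep\in(0,1]$,
\[
\inf_{v|_B=0}\det(\ep^2+Y_v^*Y_v)\le(1+\ep)^n\sum_{I,J\subset B}\ \sum_{T\subset B^c}\ep^{|T|}\,|Y[I\cup T,J\cup T]|^2 .
\]
\end{claim}

\begin{proof}
Call a polynomial stable if it vanishes identically or has no zero with all variables in the open upper half-plane. By Hurwitz's theorem, giving real values to some variables preserves stability. The polynomial
\[
G(\alpha,\beta)=\det\big(\diag\beta+Y^*(\diag\alpha)Y\big)=\sum_{|I|=|J|}|Y[I,J]|^2\prod_{z\notin I}\alpha_z\prod_{z\in J}\beta_z
\]
is stable, since a matrix with positive definite imaginary part is invertible. By \eqref{CB}, with $\theta=e^{-2v}$,
\[
\det(\ep^2+Y_v^*Y_v)=G(\theta,\ep^2\theta)\Big/\prod_z\theta_z .
\]

Let $R$ be a nonzero stable polynomial with nonnegative coefficients, affine in each variable. Set
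\[
\mathcal T_zR=(\partial_{\alpha_z}+\ep\,\partial_{\beta_z})R\big|_{\alpha_z=\beta_z=0}.
\]
On the product of upper half-planes, each logarithmic derivative of $R$ has nonpositive imaginary part. By the open mapping theorem, $(\partial_{\alpha_z}R+\ep\,\partial_{\beta_z}R)/R$ vanishes there either everywhere or nowhere. Hence $\mathcal T_zR$ is stable.

Give positive values to all the other variables, and write $R=r_0+r_1\alpha_z+r_2\beta_z+r_3\alpha_z\beta_z$. Then $r_0r_3\le r_1r_2$. Otherwise $\beta_z=-(r_0+r_1\alpha_z)/(r_2+r_3\alpha_z)$ would lie in the upper half-plane whenever $\alpha_z$ does, contradicting stability. Consequently
\[
\inf_{\theta_z>0}\frac{R(\theta_z,\ep^2\theta_z)}{\theta_z}=r_1+\ep^2r_2+2\ep\sqrt{r_0r_3}\le r_1+\ep^2r_2+\ep(r_1+r_2)=(1+\ep)\,\mathcal T_zR .
\]
Starting from $G$, apply this successively to all $z\notin B$. The operator $\mathcal T_z$ keeps the terms with $z\notin I\cup J$, multiplies those with $z\in I\cap J$ by $\ep$, and removes the rest. For $z\in B$ we have $\alpha_z=1$ and $\beta_z=\ep^2\le1$. The claim follows.
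\end{proof}

\begin{proof}[Proof of Lemma \ref{saddle}]
Take $Y=D_{gt}$ and $P_{IJ}=Y[I,J]$ for $I,J\subset B$. The diagonal of $Y$ is $w$, so $Y[I\cup T,J\cup T]=\pm\partial_TP_{IJ}$. Since $|P_{IJ}|\le Z$, Claim \ref{stable} gives
\[
\inf_{v\in\cV}\Psi_\ep(gt+v;w)\le\log Z+\frac{\ep n}2+\frac12\log\mathcal R,\qquad
\mathcal R=\sum_{I,J:\ P_{IJ}\not\equiv0}\ \sum_{T\subset B^c}\ep^{|T|}\Big|\frac{\partial_TP_{IJ}}{P_{IJ}}\Big|^2 .
\]
By \eqref{frac} and the subadditivity of $a\mapsto a^{s/2}$, we have $\E\mathcal R^{s/2}\le16^V(1+C_0\ep^{s/2})^n$. Thus
\[
\mathbb P(\log\mathcal R>\eta n)\le16^V\exp\big(n(C_0\ep^{s/2}-s\eta/2)\big).
\]
Since $V=o(n)$, it suffices to take $\ep\le\eta$ with $C_0\ep^{s/2}<s\eta/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{derand}]
We first bound the gradient. The infimum may be restricted to those $u=gt+v$ with $\Psi_\ep(u)\le\Psi_\ep(gt)\le Cn$. For these, \eqref{CB} gives $\Psi_1(u)\le\Psi_\ep(u)-n\log\ep\le C_\ep n$.

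Consider the directed edges $(z,z+e)$ of $Q$, where $e$ is the forward time step or any spatial unit step. The entry of $D_u$ on such an edge is $a_ee^{u(z+e)-u(z)}$, with a fixed $a_e\ne0$. Divide these edges into a bounded number of classes, so that the distance between two edges of one class exceeds the range of $D$. For any subfamily of a class, the submatrix with rows $z$ and columns $z+e$ is diagonal. By \eqref{CB}, the sum of $\log^+|a_ee^{u(z+e)-u(z)}|$ over a class is therefore at most $\Psi_1(u)$. Hence
\[
\sum_z\big(v(z+e)-v(z)\big)_+\le C_\ep n\quad\text{for each such }e .
\]
The time increments of $v$ sum to zero, so their negative parts obey the same bound. Thus $v\in\cV(C')$ for a deterministic $C'=C'(\ep)$.

Next we reduce to few functions. For $K\ge2$ and $\vartheta\in[0,1)$, let $\bar v=K\lfloor v/K+\vartheta\rfloor$. Then $\bar v\in\cV$ and $|\bar v-v|\le K$, and
\[
\int_0^1|\bar v(z)-\bar v(z')|\,d\vartheta=|v(z)-v(z')| .
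\]
So for some $\vartheta$, the function $\bar v$ belongs to the set $\mathcal N$ of $K\Z$-valued elements of $\cV(C')$. An element of $\mathcal N$ is determined by its time increments divided by $K$. These form an integer vector with at most $n$ entries and $\ell^1$ norm at most $C'n/K$. Therefore
\[
|\mathcal N|\le K^{C'n/K}\Big(\sum_{j\in\Z}K^{-|j|}\Big)^n=e^{\kappa(K)n},\qquad\text{where }\kappa(K)\to0\text{ as }K\to\infty .
\]
Put $\Theta(\bar v;w)=\min_{\|v'\|_\infty\le K}\Psi_\ep(gt+\bar v+v';w)$. We have shown that
\[
\inf_{v\in\cV}\Psi_\ep(gt+v;w)\ge\min_{\bar v\in\mathcal N}\Theta(\bar v;w).
\]
By (P4), $\Theta$ is $(2\ep)^{-1}$-Lipschitz in $w$ for the $\ell^1$ norm, whatever $K$ and $\bar v$ are.

Finally we use concentration. Choose $r$ with $\E|w_r(0)-w_\infty(0)|\le\ep\eta^2$. For large $N$, both $\E\|w-w_r\|_1$ and $\E\|\hat w-w_r\|_1$ are at most $2\ep\eta^2n$. So with probability at least $1-\eta$ we have $|\Theta(\bar v;w)-\Theta(\bar v;w_r)|\le\eta n$ for all $\bar v$. Also $|\E\Theta(\bar v;w_r)-\E\Theta(\bar v;\hat w)|\le\eta n$.

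For large $M,N$, the variable $\Theta(\bar v;w_r)$ depends on at most $2n$ of the independent variables $\omega_z$. Changing one of them changes it by at most $c=(2r+1)^{d+1}L/\ep$. McDiarmid's bounded differences inequality gives
\[
\mathbb P\big(\Theta(\bar v;w_r)\le\E\Theta(\bar v;w_r)-\eta n\big)\le e^{-\eta^2n/c^2}.
\]
As $c$ does not depend on $K$, we can now fix $K$ with $\kappa(K)<\eta^2/c^2$ and take a union bound over $\mathcal N$. By (P2), $\Theta(\bar v;\hat w)\ge\Psi_{\ep'}(gt+\bar v;\hat w)$ with $\ep'=\ep e^{-2K}$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{average}]
Take a sequence of deterministic $v\in\cV(C')$ that realizes the lower limit, and extend $v$ by zero to all times. Fix a small $\delta>0$. The constants $C$ below may depend on $\ep'$ and $C'$, but not on $\delta$. Let
\[
Q^+=\{-3\delta M\le t\le(1+3\delta)M\}\times\Lambda,\qquad Q'=\{-2\delta M\le t\le(1+2\delta)M\}\times\Lambda' .
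\]
Here $\Lambda'=\Lambda$ on the torus, and $\Lambda'=\Lambda\cap[2\delta N,(1-2\delta)N]^d$ in the box. Let $\Omega_\delta$ be the limit of $Q'$ in the coordinates $(t/M,x/N)$.

The entries of $D_{gt+v}$ with an index in $Q^+\setminus Q$ are bounded, because $v$ vanishes at both indices. Setting them to zero and using (P4), we get $\Psi^{Q^+}_{\ep'}\le\Psi^Q_{\ep'}+C\delta n$. If $Q'+y\subset Q^+$, then (P3), (P1) and the invariance of $\hat w$ give
\begin{equation}\label{shift}
\E\Psi^Q_{\ep'}(gt+v)\ge\E\Psi^{Q'}_{\ep'}\big(gt+v(\cdot+y)\big)-C\delta n .
\end{equation}

Let $\phi\ge0$ be a nonzero smooth function supported in $(-1,1)$. In the box, let $\pi(y)$ be the probability weights proportional to $\phi(y_0/\delta M)\prod_{j\ge1}\phi(y_j/\delta N)$. On the torus, keep the first factor and make $\pi$ uniform in space. Put $\tilde v=\sum_y\pi(y)v(\cdot+y)$. Averaging \eqref{shift} and using convexity, we may replace $v(\cdot+y)$ there by $\tilde v$.

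The weights are $O_\delta(1/n)$. Their increments are $O_\delta(1/(nM))$ in time and $O_\delta(1/(nN))$ in space. Since $\|\nabla v\|_1\le C'n$, the increments of $\tilde v$ are uniformly bounded and uniformly Lipschitz as functions of $(t/M,x/N)$. Along a subsequence they converge uniformly to a continuous field $(p,q):\Omega_\delta\to\R\times\R^d$. Averaging does not increase the $\ell^1$ norm, so
\begin{equation}\label{BV}
\int_{\Omega_\delta}(|p|+|q|)\le C' .
\end{equation}
By (P5) and $F_{\ep'}\ge F$, the lower limit in the lemma is at least
\begin{equation}\label{low}
\int_{\Omega_\delta}F(g+p,q)-C\delta .
\end{equation}
The function $\tilde v$ vanishes at both time ends of $Q'$. Hence $\tilde v/M$ converges uniformly to $U(t,x)=\int_{-2\delta}^tp(t',x)\,dt'$, and $p$ has time average zero for each $x$. We now bound the integral in \eqref{low} in each case.

On the torus, $q=0$ by construction. In case III we have $\tilde v=O(M)=o(N)$, so the integral of $q$ along every spatial segment vanishes, and again $q=0$. In both situations, Jensen's inequality gives the lower bound $|\Omega_\delta|F(g,0)$.

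In case I we use $F(g+p,q)\ge\cF_\infty(g+p)$. The function $\cF_\infty$ is convex, so Jensen's inequality gives the lower bound $|\Omega_\delta|\cF_\infty(g)$.

In case II we have $\tilde v/N\to\gamma U$, so $U$ is $C^1$ and $q=\gamma\nabla_xU$. Rescale $\Omega_\delta$ affinely to the unit cube. This turns $U$ into a competitor in \eqref{var}, so
\[
\cF_\gamma(g)\le\frac1{|\Omega_\delta|}\int_{\Omega_\delta}F\big(g+(1+4\delta)p,(1-4\delta)q\big)\le\int_{\Omega_\delta}F(g+p,q)+C\delta .
\]
The last step uses \eqref{BV} and the Lipschitz property of $F$.

In all cases \eqref{low} is at least $\cF-C\delta$. Let $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{ext}}

For fixed $N$, the exponents exist by the subadditive ergodic theorem, and $S_{M,N}(g)$ converges boundedly to $V^{-1}\sum_k(\lambda_k-g)_+$. Choose $M(N)\ge N^2$ so that the $L^1$ distance between them is at most $1/N$. Then apply Theorem \ref{torus}, or case I of Theorem \ref{box}. Weak convergence of the measures follows as before.

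In (1) we have $b=-1$ and $c_y=-1$ for $|y|=1$, and $w$ is the energy minus the potential. Then (H1) holds for $s$ below the H\"older exponent, and (H2) is trivial.

For (2), let $\omega_{t+1,x}$ be an i.i.d.\ sequence of uniform points in $[0,1)\times[0,\max\rho]$. We realize $\xi_{t+1}(x)$ as the abscissa of the first point under the graph of $\rho(\cdot-m)$, where $m=f(\xi_t(x))+(A\xi_t)(x)$. Suppose that two values $m,m'$ give densities at $L^1$ distance $2\delta$. Then the outcomes differ with probability at most $2\delta/(1+\delta)$. Since $\delta\le1-\rho_0$, this is at most $1-\rho_0/2$. It is also at most $\|\rho'\|_{L^1}|m-m'|$.

For two solutions driven by the same $\omega$, use the first bound when they differ at $x$ and the second when they agree there. The largest probability of disagreement at a site then contracts at each step by the factor
\[
\theta=1-\rho_0/2+\|\rho'\|_{L^1}\sum_y|c_y|<1 .
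\]
Start from the zero configuration at a time tending to $-\infty$. On $\Lambda$ and on $\Z^d$, this produces the unique stationary solution as a function of $\omega$. On $\Z^d$ that function commutes with translations. If $\ell$ is the range of $A$ and $x$ is farther than $\ell j$ from the boundary of $\Lambda$, the two stationary solutions differ at $(t,x)$ with probability at most $2\theta^j$. This gives (H2).

Given all other values of $\xi$, the density of $\xi_t(x)$ is proportional to a product of a bounded number of values of $\rho$. It is therefore uniformly bounded. As $f'$ is analytic and not constant, there is $k$ such that $\{|f'-\zeta|\le\delta\}$ has measure at most $C\delta^{1/k}$, uniformly in $\zeta$. So (H1) holds for $s<1/k$. \qed

\section{Further discussion}\label{disc}

\subsection{Transition between the regimes}

Jensen's inequality and the choice $U=0$ give $\cF_\infty\le\cF_\gamma\le\cF_0$. Theorem \ref{box} holds along every sequence, so a diagonal argument shows that $\cF_\gamma(g)$ is continuous in $\gamma\in[0,\infty]$. Thus the limit in the box is independent of $\gamma$ exactly when $h=0$ minimizes $F(g,\cdot)$ for every $g$. This happens if $c_y=c_{-y}$ and the law of $w_\infty$ is invariant under $x\mapsto-x$, since $F(g,\cdot)$ is then even. In particular, the Anderson strip has a single limiting spectrum, for both boundary conditions and all ratios.

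Without this symmetry the regimes can differ. Take $d=1$, $b=0$, $L=1$ and nearest-neighbour couplings $c_1=16$, $c_{-1}=1/16$. Then $\mathsf D_{0,0}$ is $16$ times a unitary plus an operator of norm less than $3$. On the other hand, $\|\mathsf D_{0,h}\|\le4$ when $e^h=1/16$. Hence
\[
\cF_\infty(0)\le\log4<\log13\le\cF_0(0).
\]
Here the sum of the positive exponents per site depends on the order of the limits, and case II realizes every intermediate value.

\subsection{The entropy potential}

Lepri, Politi and Torcini \cite{LPT} conjectured that the temporal and spatial Lyapunov spectra of a chain derive from one potential. For \eqref{rec} with $d=1$, nearest-neighbour coupling and i.i.d.\ $w$, this follows from Theorem \ref{torus}.

The temporal spectrum at spatial growth rate $h$ is that of the torus with couplings $c_{\pm1}e^{\pm h}$. Its limit is $\partial_g^2F(\cdot,h)$. For the spatial spectrum at temporal growth rate $g$, one makes time periodic and solves $\mathsf D_{g,0}\psi=0$ for $\psi(\cdot,x+1)$. This is again a recursion of the form \eqref{rec}, with $t$ and $x$ exchanged and with space-time operator $-\mathsf D_{g,0}/c_1$. Its limiting spectrum is therefore $\partial_h^2F(g,\cdot)$. If $b=0$, one of its two couplings vanishes. This is harmless on the torus: nonvanishing was used only for the gradient bound in Lemma \ref{derand}, and increments around a cycle sum to zero. So $F$ is the conjectured potential for these chains.

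\subsection{The Hatano--Nelson model}

Let $H=A+\diag(w(x))$ on $\Lambda$, with bounded i.i.d.\ entries $w(x)$ satisfying (H1). This includes the non-Hermitian Anderson model of \cite{HN}, whose limiting spectrum for $d=1$ was found by Goldsheid and Khoruzhenko \cite{GK}. Define $\Phi_\zeta(h)$ as in \eqref{F}, from the operator $H-\zeta$ on $\ell^2(\Z^d)$ with couplings $c_ye^{h\cdot y}$.

\begin{thm}\label{HNthm}
For every $d$ and every $\zeta\in\mathbb C$, the quantity $V^{-1}\log|\det(H-\zeta)|$ converges in probability to $\Phi_\zeta(0)$ on the torus, and to $\inf_h\Phi_\zeta(h)$ in the box. The empirical eigenvalue distribution of $H$ converges weakly in probability to $(2\pi)^{-1}\Delta_\zeta$ applied to this limit.
\end{thm}

\begin{proof}
We use Section \ref{proofs} without the time variable, with $Q=\Lambda$, $B=\emptyset$ and $D=H-\zeta$, so that $Z=|\det D|$. For the upper bound, apply (P1) and (P5) with $u=0$ on the torus and $u=h\cdot x$ in the box. The variable $\Psi_\ep(u)$ concentrates about its mean by (P4) and McDiarmid's inequality.

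For the lower bound, Lemma \ref{saddle} is unchanged. In Lemma \ref{derand}, normalize $v$ to vanish at one site, and count $\mathcal N$ by the increments along a spanning tree. In Lemma \ref{average} take $Q^+=Q$. Then $q=0$ on the torus, and in the box we bound $\Phi_\zeta(q)$ below by its infimum.

Finally, $\|H\|$ is bounded, so the functions $V^{-1}\log|\det(H-\cdot)|$ are uniformly bounded in $L^2_{\rm loc}(\mathbb C)$. They therefore converge in $L^1_{\rm loc}$ in probability, and we may apply the Laplacian.
\end{proof}

On the torus the limit is the Brown measure of the infinite operator. Convergence to the Brown measure is known after adding a full Gaussian matrix \cite{Sn}; here diagonal randomness suffices. In the box, the limit is the version for disordered systems of the amoeba formula proposed by Wang, Song and Wang \cite{WSW}.

\subsection{Open questions}

\begin{que}
Does Theorem \ref{ext} hold for Bernoulli potentials, or for coupled map lattices without noise? In both cases (H1) fails.
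\end{que}

\begin{que}
For the Anderson strip, does the limiting spectrum have a bounded density near zero? This would be consistent with a smallest positive exponent of order at least $1/V$.
\end{que}

\begin{que}
Describe the local statistics of the finite-time exponents of \eqref{rec}, and compare them with the critical kernels of \cite{LWW}.
\end{que}

\end{document}
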